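# The gyration radius of long-range self-avoiding walk and oriented percolation: arbitrary spread and the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the step distribution of self-avoiding walk, or the bond probabilities of oriented percolation, decay like $|x|^{-d-\alpha}$. Chen and Sakai determined the large-time asymptotics of the gyration radius for $d>2(\alpha\wedge2)$, assuming that the model is sufficiently spread out. We remove this assumption for $d>2\alpha$, which is their whole range of dimensions when $\alpha\le2$. For subcritical oriented percolation we also remove the restriction on $d$. At the critical dimension $d=2\alpha<4$, we prove that spread-out self-avoiding walk has a stable limit distribution and gyration radius asymptotic to a constant times $t^{1/\alpha}(\log t)^{1/(4\alpha)}$.

## 1. Introduction

### 1.1. Motivation

Let $D$ be a $\mathbb Z^d$-symmetric probability distribution on $\mathbb Z^d$, and put $\hat D(k)=\sum_xe^{ik\cdot x}D(x)$. We assume that, for some $\alpha,v_\alpha>0$, as $|x|\to\infty$ and $k\to0$,
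$$
D(x)\asymp|x|^{-d-\alpha},\qquad 1-\hat D(k)\sim v_\alpha|k|^{\alpha\wedge2}\times\begin{cases}1,&\alpha\ne2,\\ \log(1/|k|),&\alpha=2.\end{cases}\tag{1.1}
$$
Here $f\asymp g$ means that $f/g$ is bounded away from $0$ and $\infty$. The basic example is the Kac potential with spread $L\ge1$,
$$
D(x)=\frac{h(x/L)}{\sum_yh(y/L)},\tag{1.2}
$$
where $h$ is symmetric, $h(x)\asymp(|x|\vee1)^{-d-\alpha}$ on $\mathbb R^d$, and $h(x)\sim|x|^{-d-\alpha}$ at infinity.

For self-avoiding walk, $\varphi_t(x)$ is the sum of $\prod_sD(\omega_s-\omega_{s-1})$ over self-avoiding $t$-step paths $\omega$ from $o$ to $x$. For oriented percolation, the bonds $((u,s),(v,s+1))$ are occupied independently with probability $pD(v-u)$, and $\varphi_t(x)$ is the probability of an occupied path from $(o,0)$ to $(x,t)$. The critical point $p_c$ is where $\sum_{t,x}\varphi_t(x)$ diverges. For self-avoiding walk we set $p=1$. In both models, $m_c$ is the radius of convergence of $\sum_tm^t\sum_x\varphi_t(x)$, and the gyration radius of order $r\in(0,\alpha)$ is
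$$
\xi_t^{(r)}=\Big(\sum_x|x|^r\varphi_t(x)\Big/\sum_x\varphi_t(x)\Big)^{1/r}.
$$

Building on the limit theorems of [5, 6, 10], Chen and Sakai [7] found the order of $\xi^{(r)}_t$ and the exact asymptotics of its one-coordinate version. They assume $d>2(\alpha\wedge2)$ and $L\gg1$, the latter to make the lace expansion converge. The later work on two-point functions in [8, 14] also assumes $L\gg1$. Two questions remain: whether large $L$ is needed, and what happens at the critical dimension.

### 1.2. Main results

For $\gamma\in\{0,\frac14\}$, let
$$
A_t=(\log t)^\gamma,\qquad \ell_t=\begin{cases}(v_\alpha tA_t)^{1/(\alpha\wedge2)},&\alpha\neq2,\\ (v_2t\log\sqrt t)^{1/2},&\alpha=2.\end{cases}
$$
Let $Y$ be the random vector in $\mathbb R^d$ with characteristic function $e^{-|k|^{\alpha\wedge2}}$. Subordination to a Gaussian vector gives
$$
\mathbb E|Y|^r=\frac{2^r\,\Gamma(\frac{d+r}2)}{\Gamma(\frac d2)}\times\begin{cases}\Gamma(1-\frac r\alpha)/\Gamma(1-\frac r2),&\alpha<2,\\1,&\alpha\ge2.\end{cases}
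$$

**Theorem 1.1.** *Assume only (1.1), and consider one of the following:*

- *(a) self-avoiding walk with $d>2\alpha$;*
- *(b) oriented percolation with $p=p_c$ and $d>2\alpha$;*
- *(c) oriented percolation with $0<p<p_c$ and any $d\ge1$.*

*Let $\gamma=0$. There are $C_{\rm I},C_{\rm II}\in(0,\infty)$ such that, for all $k\in\mathbb R^d$ and $r\in(0,\alpha)$, as $t\to\infty$,*
$$
\sum_x\varphi_t(x)\sim C_{\rm I}\,m_c^{-t}A_t,\qquad \frac{\sum_xe^{ik\cdot x/\ell_t}\varphi_t(x)}{\sum_x\varphi_t(x)}\to e^{-C_{\rm II}|k|^{\alpha\wedge2}},\tag{1.3}
$$
$$
\xi_t^{(r)}\sim(\mathbb E|Y|^r)^{1/r}\,C_{\rm II}^{1/(\alpha\wedge2)}\,\ell_t.\tag{1.4}
$$
*If $\alpha\le2$, then $C_{\rm II}=pm_cC_{\rm I}$.*

The proof also gives (1.4) with $|x_1|$ and $|Y_1|$ in place of $|x|$ and $|Y|$. That is the formula of [7, Theorem 1.2].

**Theorem 1.2.** *Let $d\in\{1,2,3\}$ and $\alpha=d/2$, and let $D$ be given by (1.2) with $L$ sufficiently large. Then self-avoiding walk satisfies (1.3) and (1.4) with $\gamma=\frac14$ and $C_{\rm II}=m_cC_{\rm I}$. In particular,*
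$$
\sum_x\varphi_t(x)\sim C_{\rm I}\,m_c^{-t}(\log t)^{1/4},\qquad \xi_t^{(r)}\sim\mathrm{const}\cdot t^{1/\alpha}(\log t)^{1/(4\alpha)}.
$$

Thus, for $\alpha<2$, the inequality $d>2\alpha$ in Theorem 1.1(a) cannot be relaxed to $d\ge2\alpha$. The exponent $\frac14$ is known for the susceptibility of four-dimensional weakly self-avoiding walk [1]. Logarithmic corrections to the end-to-end distance are known for a hierarchical model [4], and long-range weakly self-avoiding walk just below the critical dimension is treated in [15]. Theorem 1.2 concerns strictly self-avoiding walk of fixed length on $\mathbb Z^d$.

One would like to treat every $L$ and every $d\ge2(\alpha\wedge2)$, and we fall short of this. For $4<d\le2\alpha$, cases (a) and (b) are still known only for $L\gg1$; that range contains models that are effectively short-range. Theorem 1.2 needs large $L$, and covers neither oriented percolation nor $d=4$. We do not study error terms such as those in [7, Theorem 1.1].

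### 1.3. Outline and notation

We cut a path at its steps of length greater than $R$. Two pieces separated by such a step rarely meet, so the model is close to a renewal process. We control the pieces by induction on $R$, and then let $R$ grow with $t$. The lace expansion is not used.

Following the cutoff $R$ and bootstrapping the susceptibility is Hutchcroft's method for unoriented long-range percolation [12]. He points out there that it applies to self-avoiding walk, so the idea behind (4.2) is his. In [13] he obtains logarithmic corrections for that model from the second order of the same flow. Approximations by chains of subcritical objects also appear in [2, 9], and a related large-time analysis of subcritical contact processes is in [16]. The new ingredients here are the interaction bound for oriented percolation, the passage to fixed time, and the second-order analysis of self-avoiding walk.

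Let $\varphi^R_t$ be the two-point function when steps or bonds of spatial length greater than $R$ are forbidden. For $m>0$, put
$$
G^R_t=m^t\varphi^R_t,\qquad a^R_t=\sum_xG^R_t(x),\qquad \chi_R=\sum_ta_t^R,\qquad \langle\Phi\rangle_R=\sum_{t,x}\Phi(t,x)G_t^R(x).
$$
We omit the index $R=\infty$. Let $W=mpD$, and let $W_{R,R'}$ be its restriction to $R<|y|\le R'$, with total mass $w_{R,R'}$. Put $w_R=w_{R,\infty}$ and $\sigma_R^2=\sum_{|y|\le R}|y|^2W(y)$. For large $R$, we have $w_R\asymp w_{R,2R}\asymp R^{-\alpha}$ and $\|W_{R,\infty}\|_\infty\le CR^{-d-\alpha}$. We write $*$ for convolution in one variable and $\star$ for space-time convolution, with $W$ placed at time 1.

When $\chi_R<\infty$, a *block* is the pair $(\tau,X)=(s+1,u+y)$, where $(s,u,y)$ has law $G_s^R(u)W_{R,\infty}(y)/(\chi_Rw_R)$. It represents a piece followed by a long step. Define
$$
T_R=\mathbb E\tau,\qquad V_R=\frac{T_R}{\chi_R},\qquad U_R=\frac{\langle|x|^2\rangle_R}{\chi_R^2},\qquad \rho_R=\begin{cases}R,&\alpha<2,\\R\sqrt{\log R},&\alpha=2,\\R^{\alpha/2},&\alpha>2.\end{cases}
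$$

### 1.4. Organization

Section 2 contains the decomposition at a long step. In Section 3 we derive both theorems from two key propositions about blocks, which are proved in Section 4.

## 2. Preliminaries

Both models satisfy
$$
G^R_{s+t}\le G^R_s*G^R_t.\tag{2.1}
$$
Hence $a_t\ge1$ when $m=m_c$. Also, if $\chi_R<\infty$, then $a_t^R$ decays exponentially, and for finite $R$ all space-time moments of $G^R$ are finite.

Let $N_s=s+1$ for self-avoiding walk. For oriented percolation, let $N^R_s=\sum_{i\le s}\sum_x\varphi^R_i(x)$. We use the notation $N_s^R$ for both.

**Lemma 2.1.** *For $R<R'\le\infty$,*
$$
G^{R'}=G^R+G^R\star W_{R,R'}\star G^{R'}-\mathcal E,\qquad \mathcal E_t(x)=\sum_{s+1+s'=t}\ \sum_{u+y+v=x}E(s,u,y,s',v),\tag{2.2}
$$
*where $E\ge0$ vanishes unless $R<|y|\le R'$, and*
$$
\sum_yE(s,u,y,s',v)\le p\,\|W_{R,R'}\|_\infty\;N^R_sG^R_s(u)\;N^{R'}_{s'}G^{R'}_{s'}(v).\tag{2.3}
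$$

*Proof.* For self-avoiding walk, split the path at its first step $y$ longer than $R$. Let $E$ be the weight of the configurations in which the two parts meet. Given their shapes, at most $(s+1)(s'+1)$ values of $y$ make them meet. This proves (2.3).

For oriented percolation, let $P^{(s)}$ be the probability of a connection to $(x,t)$ when the cutoff is $R$ in the first $s$ time steps and $R'$ afterwards. Then $\varphi^{R'}_t(x)-\varphi^R_t(x)=\sum_{s<t}(P^{(s)}-P^{(s+1)})$.

Let $A$ be the set of sites reached from $(o,0)$ at time $s$ with cutoff $R$. Let $x-B$ be the set of sites at time $s+1$ that reach $(x,t)$ with cutoff $R'$. These sets are independent. By reflection, $B$ is distributed as the section at time $s'=t-s-1$ of the cluster with cutoff $R'$.

The difference $P^{(s)}-P^{(s+1)}$ is the probability that some bond from $A$ to $x-B$ with length in $(R,R']$ is occupied, while none of length at most $R$ is. Enumerate the bonds and decompose according to the first occupied long one. This gives (2.2) with
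$$
E=m^{s+s'}W_{R,R'}(y)\,\mathbb E[\mathbf 1_{\{u\in A\}}\mathbf 1_{\{v\in B\}}Q].
$$
Here $Q$ is the conditional probability, given $A$ and $B$, that a short bond or an earlier long bond from $A$ to $x-B$ is occupied. Since
$$
Q\le\sum_{u'\in A,\,v'\in B}pD(u+y+v-u'-v'),
$$
we have $\sum_yQ\le p|A||B|$. It remains to prove the following bound, which applies equally to $B$:
$$
\mathbb E[\mathbf 1_{\{u\in A\}}|A|]\le N_s^R\varphi_s^R(u).\tag{2.4}
$$

Enumerate the paths from $(o,0)$ to $(u,s)$, and condition on $\omega$ being the first occupied one. This says that $\omega$ is occupied and that a decreasing event holds for the bonds outside $\omega$. Every site of $A$ is reached from some $(\omega_i,i)$ without using a bond of $\omega$. The number of sites reached in this way is an increasing function of the bonds outside $\omega$, with mean at most $N_s^R$. The Harris inequality gives (2.4). ∎

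Iterating (2.2) with $R'=\infty$ gives
$$
0\le\bar G-G=\mathcal B\star\mathcal E,\qquad\text{where}\quad \mathcal B=\sum_{j\ge0}(G^R\star W_{R,\infty})^{\star j},\quad \bar G=\mathcal B\star G^R.\tag{2.5}
$$
Thus $\bar G$ describes a string of noninteracting blocks followed by a last piece. We write $\bar a_t=\sum_x\bar G_t(x)$ and $b_t=\sum_x\mathcal B_t(x)$.

## 3. Proof of the main results

### 3.1. The key propositions

Consider the following properties, for fixed $m$ and for $R\to\infty$ along a geometric progression. The constants $V,K,U$ lie in $(0,\infty)$.

- **(P1)** $w_R\chi_R=1+O(1/\log R)$.
- **(P2)** $V_R\sim V(\log R)^{-\gamma}$ and $\mathbb Ee^{\tau/(KT_R)}\le2$.
- **(P3)** $\langle|x|^{2j}\rangle_R\le C_j\chi_R\rho_R^{2j}$ for $j=1$, and for all $j\in\mathbb N$ if $\alpha\ge2$. Moreover, $U_R\sim\sigma_R^2$ if $\alpha=2$, and $U_R\to U$ if $\alpha>2$.
- **(P4)** $\mathbb E[1-\cos\theta\tau]\ge K^{-1}(|\theta|T_R\wedge1)^2$ for $|\theta|\le\pi$.

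**Proposition 3.1.** *In the setting of Theorem 1.1, (P1)–(P4) hold with $\gamma=0$. Here $m=m_c$ in cases (a) and (c), and $m=1$ in case (b).*

**Proposition 3.2.** *In the setting of Theorem 1.2, there is an $m$ for which (P1)–(P4) hold with $\gamma=\frac14$.*

We assume these propositions for the rest of this section. We will prove $a_t\sim C_{\rm I}A_t$, which shows in every case that $m=m_c$.

### 3.2. A priori bounds

Given $t$ and $R$, put $n=t/T_R$. Consecutive values of $T_R$ have bounded ratios. So any $n\in[1,\log t]$ can be prescribed up to a constant factor, and then
$$
\log R\sim\frac{\log t}\alpha,\qquad \chi_R\asymp R^\alpha\asymp\frac{tA_t}n,\qquad \rho_R\asymp n^{-1/(\alpha\wedge2)}\ell_t.\tag{3.1}
$$
If $n$ exceeds a large constant and $n=o(\log t)$, then (P1) and (P2) give
$$
w_R\chi_R\,\mathbb Ee^{-\tau/t}\le1-\frac1{2n},\qquad\text{hence}\qquad\sum_{s\le t}b_s\le Cn.\tag{3.2}
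$$

**Lemma 3.3.** *Assume only (P1)–(P3). For $0\le r<\alpha$ and large $t$,*
$$
\sum_{s\le t}\sum_x|x|^rG_s(x)\le CtA_t\ell_t^r,\qquad \max_{s\le t}a_s\le CA_t^2.
$$

*Proof.* Choose $n$ large but bounded. By (P3) and $r<\alpha$, the displacements of a block and of a piece have $r$th moments $O(\rho_R^r)$. Summing over the number $j$ of blocks and using (3.2),
$$
\sum_se^{-s/t}\sum_x|x|^r\bar G_s(x)\le C\chi_R\rho_R^r\sum_j(j+1)^{r+1}\Big(1-\frac1{2n}\Big)^{j-1}.
$$
The first bound follows from $G\le\bar G$ and (3.1). For the second we argue as in [11]. Averaging $\sqrt{a_t}\le\sqrt{a_sa_{t-s}}\le\frac12(a_s+a_{t-s})$ over $s$ gives $\sqrt{a_t}\le\frac1{t+1}\sum_{s\le t}a_s\le CA_t$. ∎

Some $s\in[1,\chi_R+1]$ has $a_s^R\le1$. Therefore (2.1) and Lemma 3.3 give
$$
\sup_sa_s^R\le CA_t^2.\tag{3.3}
$$
By (2.3), $\sum_x\mathcal E_s(x)\le CR^{-d-\alpha}N_t^2\chi_R\max_{i\le t}a_i$ for $s\le t$. Combining this with (2.5) and (3.2) gives
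$$
\max_{s\le t}(\bar a_s-a_s)\le Cn\,N_t^2R^{-d}\max_{s\le t}a_s.\tag{3.4}
$$

### 3.3. The renewal estimate

Define
$$
\psi_1(k)=\frac{\langle1-\cos k\cdot x\rangle_R}{\chi_R},\qquad\psi_2(k)=1-\frac{\hat W_{R,\infty}(k)}{w_R},\qquad\psi=\psi_1+\psi_2.
$$

**Lemma 3.4.** *Let $n\asymp(\log t)^{1/16}$, and let $k$ depend on $t$ so that $n\psi(k)$ is bounded. Then*
$$
\sum_xe^{ik\cdot x}\bar G_t(x)=V_R^{-1}\big(e^{-n\psi(k)}+o(1)\big).
$$

*Proof.* Write $T=T_R$ and set
$$
H(\zeta)=\sum_se^{\zeta s/T}\hat G^R_s(k),\qquad F(\zeta)=e^{\zeta/T}\hat W_{R,\infty}(k)H(\zeta),\qquad M(\zeta)=\mathbb Ee^{\zeta\tau/T}.
$$
The quantity to be estimated is the coefficient of $e^{\zeta t/T}$ in $H/(1-F)$.

By (P2), $M(\zeta)=1+\zeta+O(|\zeta|^2)$ near $0$. We claim that, for some $c_1\in(0,\frac1{4K})$,
$$
|1-M(\zeta)|\ge c(|\zeta|\wedge1)\qquad[\operatorname{Re}\zeta\le c_1,\ |\operatorname{Im}\zeta|\le\pi T].
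$$
The expansion gives this on a small disc. Outside the disc, if $|\operatorname{Re}\zeta|\le c_1$ and $c_1$ is small, use (P4) and $|M(\zeta)-M(i\operatorname{Im}\zeta)|\le Cc_1$. If $\operatorname{Re}\zeta\le-c_1$, use $|M(\zeta)|\le M(-c_1)$.

We have $F(\zeta)=w_R\chi_R\mathbb E[e^{\zeta\tau/T}\cos k\cdot X]$ and $\mathbb E[1-\cos k\cdot X]\le\psi\to0$. By (P1), (P2) and the Schwarz inequality, $F-M\to0$ uniformly on $\operatorname{Re}\zeta\le\frac1{2K}$. By Rouché's theorem, $1-F$ has exactly one zero $\zeta_0$ in the above half-strip. This zero is simple, $\zeta_0\to0$, and $F'\to1$ on the segment $[0,\zeta_0]$. Also, $|1-F|\ge c$ on $\operatorname{Re}\zeta=c_1$.

Since $F(0)=w_R\chi_R(1-\psi_1)(1-\psi_2)$, we get $n\zeta_0=n\psi+o(1)$. The equation $F(\zeta_0)=1$ gives $H(\zeta_0)\sim\chi_R$.

Move the contour in Cauchy's coefficient formula to $\operatorname{Re}\zeta=c_1$. The horizontal sides cancel by periodicity, and the pole contributes
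$$
\frac{H(\zeta_0)e^{-n\zeta_0}}{TF'(\zeta_0)}=V_R^{-1}\big(e^{-n\psi}+o(1)\big).
$$
On the new contour, write $H/(1-F)=H+HF/(1-F)$. By (2.1), (P2) and (3.3), the first term contributes at most
$$
a_t^R\le\frac{CA_t^2}t\sum_{s\ge t/2}a^R_s\le CA_t^3e^{-cn}.
$$
By Parseval's identity, the second contributes at most
$$
Ce^{-c_1n}w_R\sum_s(a_s^R)^2e^{2c_1s/T}\le CA_t^2e^{-c_1n}.
$$
Both bounds tend to zero. ∎

### 3.4. Proof of (1.3)

Take $n\asymp(\log t)^{1/16}$. We first check that (3.4) is $o(A_t)$.

- In cases (a) and (b), $N_t\le Ct$, by Lemma 3.3 in case (b). So (3.4) is $O(n^3R^{2\alpha-d})$.
- In case (c), $N_t$ is bounded, and (3.4) is $O(nR^{-d})$.
- In Theorem 1.2, $t^2R^{-d}\asymp n^2A_t^{-2}$ by (3.1). So (3.4) is $O(n^3)=O(A_t^{3/4})$.

Since $G\le\bar G$, Lemma 3.4 therefore holds with $G$ in place of $\bar G$. Taking $k=0$ gives $a_t\sim V_R^{-1}\sim C_{\rm I}A_t$, where $C_{\rm I}=V^{-1}\alpha^{-\gamma}$.

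Next put $k_t=k/\ell_t$, so that $|k_t|\rho_R\to0$. By (P1) and Taylor expansion,
$$
n\psi_2(k_t)=(1+o(1))\,C_{\rm I}tA_t\Big(mp\big(1-\hat D(k_t)\big)-(1+o(1))\frac{|k_t|^2\sigma_R^2}{2d}\Big).\tag{3.5}
$$
If $\alpha<2$, then $n\psi_1(k_t)$ and the term containing $\sigma_R^2$ are both $O(n^{1-2/\alpha})$. If $\alpha\ge2$, the fourth-moment bound in (P3) gives
$$
n\psi_1(k_t)=C_{\rm I}t\,\frac{|k_t|^2U_R}{2d}+o(1).
$$
For $\alpha=2$ this cancels the term containing $\sigma_R^2$ in (3.5), which is bounded. Hence $n\psi(k_t)\to mpC_{\rm I}|k|^\alpha$ whenever $\alpha\le2$. For $\alpha>2$, (3.5) tends to zero, and $n\psi(k_t)\to C_{\rm I}U|k|^2/(2dv_\alpha)$. This proves (1.3) and the formula for $C_{\rm II}$.

### 3.5. Proof of (1.4)

By (1.3), it suffices to prove that $|x/\ell_t|^r$ is uniformly integrable under $G_t/a_t$ for every $r<\alpha$.

Suppose first that $\gamma=0$. Average (2.1) over the splitting time and apply Lemma 3.3. For every $r<\alpha$, this gives
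$$
\sum_x|x|^rG_t(x)\le\frac C{t}\sum_{s\le t}a_{t-s}\sum_x|x|^rG_s(x)\le C\ell_t^r,
$$
which suffices.

Now let $\gamma=\frac14$, and choose $n\asymp A_t^{1/2}$. We now know that $a_s\le CA_t$ for $s\le t$, so (3.4) gives $\bar a_s\le CA_t$ as well. Since $b_s=\delta_{s,0}+w_R\bar a_{s-1}$, we have $(b*b)_s\le\delta_{s,0}+Cn/T_R$ for $s\le t$.

Put $Q_s=\sum_x|x|^2G_s^R(x)$. Then $\sum_sQ_s\le C\chi_RR^2$. Averaging (2.1) gives
$$
Q_t\le CA_t\chi_RR^2/t\le CnA_tR^2.
$$
Given their durations, the pieces and long steps in $\bar G$ are independent and symmetric. Apply $1-\prod_ic_i\le\sum_i(1-c_i)$, valid for $c_i\in[-1,1]$, to their characteristic functions. For $|k|\le1/\ell_t$ we obtain
$$
\begin{aligned}
\sum_x(1-\cos k\cdot x)G_t(x)&\le C|k|^\alpha(\bar a*\bar a)_{t-1}+|k|^2(b*b*Q)_t\\
&\le CtA_t^2|k|^\alpha+CnA_t(R|k|)^2\le CA_t(\ell_t|k|)^\alpha.
\end{aligned}
$$
The last step uses $R|k|\le1$ and $nR^\alpha\asymp\ell_t^\alpha$. Averaging over $k$ in a small ball shows that $G_t/a_t$ gives mass $O(y^{-\alpha})$ to $\{|x|>y\ell_t\}$, uniformly in $t$. This completes the proof of both theorems. ∎

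## 4. Proof of the key propositions

### 4.1. Proof of Proposition 3.1

Let $R$ range over large powers of 2. In cases (a) and (b), put $\kappa=d-2\alpha$ and $\bar N_R=\chi_R$. In case (c), put $\kappa=d$ and $\bar N_R=\sum_{t,x}\varphi_t(x)<\infty$. For $\Phi\in\{1,\,t+1,\,|x|^2\}$,
$$
\langle N_t^R\Phi\rangle_R\le2\bar N_R\langle\Phi\rangle_R.\tag{4.1}
$$
For oriented percolation this holds because $N^R_t\le\bar N_R$. For self-avoiding walk it follows from $(t+1)G_t^R\le(G^R\star G^R)_t$ and symmetry.

**Proof of (P1).** First take $m$ slightly below $m_c$ in cases (a) and (c). In case (b), take $m=1$ and $p$ slightly below $p_c$. Then $\chi<\infty$. Sum (2.2), divide by $\chi_R\chi_{2R}$, and use (2.3) and (4.1) to get
$$
w_{R,2R}-CR^{-d-\alpha}\bar N_{2R}^2\le\chi_R^{-1}-\chi_{2R}^{-1}\le w_{R,2R}.
$$

The bound $\chi_R\le2/w_R$ holds for all sufficiently large $R$, because $\chi<\infty$. Suppose it holds at $2R,4R,\dots$. Summing the last display over the scales $R,2R,\dots$ gives
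$$
w_R(1-CR^{-\kappa})\le\chi_R^{-1}-\chi^{-1}\le w_R.
$$
So the bound also holds at $R$, provided that $R$ exceeds a constant independent of $m$ and $p$. By downward induction, the last display holds for all such $R$.

Let the parameter increase to its critical value, so that $\chi\to\infty$. At the critical value, where we work from now on, monotone convergence gives
$$
w_R\chi_R=1+O(R^{-\kappa}),\qquad \chi_R^{-1}-\chi_{2R}^{-1}=w_{R,2R}+O(R^{-\alpha-\kappa}).\tag{4.2}
$$

**Proof of (P2) and (P3).** Suppose that a sequence $S_R$ satisfies
$$
S_{2R}=S_R+w_{R,2R}(S_R\chi_{2R}+\chi_RS_{2R})+\Theta_R.\tag{4.3}
$$
By (4.2), the factors $1-w_{R,2R}\chi_R$ and $1+w_{R,2R}\chi_{2R}$ equal $\chi_R/\chi_{2R}$ and $\chi_{2R}/\chi_R$, up to relative errors $O(R^{-\kappa})$. Hence
$$
\frac{S_{2R}}{\chi_{2R}^2}=(1+O(R^{-\kappa}))\frac{S_R}{\chi_R^2}+(1+O(R^{-\kappa}))\frac{\Theta_R}{\chi_R\chi_{2R}}.\tag{4.4}
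$$

Take $S_R=\langle t+1\rangle_R$. In (2.2) we have $t+1=(s+1)+(s'+1)$. So (2.3) and (4.1) give (4.3) with $\Theta_R=O(R^{-\kappa}S_{2R})$. Thus $V_{2R}=(1+O(R^{-\kappa}))V_R$, and $V_R$ converges to a positive limit. By (2.1), $\sum_t\binom{t+j}ja_t^R\le\chi_R^{j+1}$, so $\mathbb E\tau^j\le j!\,\chi_R^j$. As $\chi_R\asymp T_R$, this proves (P2).

Take $S_R=\langle|x|^2\rangle_R$. In the error term of (2.2), use $|x|^2\le3(|u|^2+|y|^2+|v|^2)$. This gives
$$
\Theta_R=\chi_R\chi_{2R}(\sigma_{2R}^2-\sigma_R^2)+O\big(R^{-\kappa}(S_{2R}+R^2\chi_{2R})\big).
$$
Since $\sigma_{2R}^2-\sigma_R^2\asymp R^{2-\alpha}$, we obtain
$$
U_{2R}=(1+O(R^{-\kappa}))(U_R+\sigma_{2R}^2-\sigma_R^2).
$$
Therefore $U_R=O(R^{2-\alpha})$ if $\alpha<2$, $U_R\sim\sigma_R^2\asymp\log R$ if $\alpha=2$, and $U_R\to U\in(0,\infty)$ if $\alpha>2$.

Finally, take $S_R=\langle x_1^{2j}\rangle_R$ with $j\ge2$, and argue by induction on $j$. Expand $(u_1+y_1+v_1)^{2j}$ in (2.2) and drop $\mathcal E$. Terms with an odd power vanish. Apart from the terms displayed in (4.3), only lower moments of the pieces occur, so $\Theta_R\le CR^{-\alpha}\chi_R^2\rho_R^{2j}$. Since $R^{-\alpha}\rho_R^{2j}$ grows geometrically, (4.4) gives $S_R\le C\chi_R\rho_R^{2j}$. This proves (P3).

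**Proof of (P4).** Lemma 3.3 does not use (P4), so we know that $\sup_ta_t<\infty$. Let $\phi(s)=1-\cos\theta s$. Then $\phi(s)\le2\phi(t+s+1)+2\phi(t+1)$. Multiply by $a^R_{t+s}$, use $a^R_{t+s}\le a^R_ta^R_s$ in the last term, and sum over $t$:
$$
\phi(s)\sum_{t\ge s}a_t^R\le2(1+a^R_s)\,\chi_R\,\mathbb E\phi(\tau).
$$
If $\delta$ is a small constant and $s\le\delta T_R$, the sum on the left is at least $\chi_R/2$. Among these integers $s$ there is one with $\phi(s)\ge c(|\theta|T_R\wedge1)^2$. This proves (P4). ∎

### 4.2. Proof of Proposition 3.2

Here $d=2\alpha\le3$, $m\in[\frac12,2]$ and $D(x)\asymp L^\alpha(|x|\vee L)^{-d-\alpha}$. The scales are $R_j=\Lambda^jL$, where $\Lambda$ is chosen below. At the initial scale $R_0=L$ we declare *every* step long. The only piece is then a single vertex, and $\chi_{R_0}=1$, $w_{R_0}=m$. At all scales, $w_R\asymp(L/R)^\alpha$. Constants are independent of $L$, $m$, $R$ and the scale ratio until these are fixed in Section 4.2.4.

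#### 4.2.1. Chains of pieces

Fix a scale $R$ and drop it from the notation. A *piece* is a self-avoiding path from $o$ without long steps, sampled with probability proportional to its weight. Its number of vertices is $\tau$, and its largest distance from $o$ is $\varrho$. For two independent pieces, let $Z$ be the number of translations of the second that meet the first. Put
$$
\bar Z=\mathbb EZ,\qquad g=\bar Z/R^d,\qquad u=\bar Z/\chi^2,\qquad \eta=(w\chi)^{-1}-1.
$$
The induction hypothesis is that $\chi<\infty$ and
$$
\|Z\|_3\le K\bar Z,\quad \|\varrho\|_2\le KR,\quad \mathbb Ee^{\tau/(4T)}\le2,\quad \mathbb E\cos\theta\tau\le\tfrac34\ \ [T^{-1}\le|\theta|\le\pi].\tag{H}
$$
It holds at $R_0$ for any $K\ge1$. It implies (P4) with constant $\frac1{16}$: for $0<|\theta|<1/T$, use $1-\cos j\theta\tau\le j^2(1-\cos\theta\tau)$ with $j=\lceil1/(|\theta|T)\rceil$.

Let $R'=\lambda R$ be a larger scale, and mark its quantities with primes. Put
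$$
q=w_{R,R'}\chi,\qquad \nu=(1-q)^{-1},\qquad J=W_{R,R'}/w_{R,R'}.
$$
We assume (H) and
$$
|\eta|\le\frac{w'}{2w},\qquad \lambda\text{ is sufficiently large},\qquad \nu^{10}g\text{ is sufficiently small}.\tag{4.5}
$$
Since $1-q=\chi(w\eta+w')$, we have $\nu\asymp\lambda^\alpha$.

A *chain* consists of independent pieces $\omega_0,\dots,\omega_N$ joined by independent jumps of law $J$, where $\mathbb P(N=n)=(1-q)q^n$. Let $I$ be the number of pairs of its pieces that meet. Cutting a walk at its long steps shows that
$$
\chi'=\chi\nu\,\mathbb P(I=0),\tag{4.6}
$$
and that a piece at scale $R'$ is a chain conditioned on $I=0$.

**Lemma 4.1.** *With $\bar l=l\wedge\nu$, for all $l\ge1$ and $z,z'\in\mathbb Z^d$,*
$$
J^{*l}(z)\le CR^{-d}\bar l^{\,-2},\qquad |J^{*l}(z'+z)-J^{*l}(z')|\le CR^{-d}\bar l^{\,-9/4}(1+|z|/R)^{1/2}.
$$

*Proof.* The case $l=1$ is clear. Convolution with a probability distribution preserves both bounds, so we may assume $2\le l\le\nu$.

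For $R\le s\le R'/2$, the law $J$ dominates $c(R/s)^\alpha$ times the uniform law on a lattice cube of side comparable to $s$. Hence $1-|\hat J(k)|\ge c(R/s)^\alpha(s|k|\wedge1)^2$ on $[-\pi,\pi]^d$. Optimizing over $s$ gives
$$
1-|\hat J(k)|\ge c(R|k|\wedge1)^\alpha\qquad[|k|\ge1/R'].\tag{4.7}
$$
The region $|k|\le1/R$ therefore contributes $O(R^{-d}l^{-d/\alpha})=O(R^{-d}l^{-2})$ to $\int|\hat J|^l$. The rest contributes at most $Ce^{-cl}\int|\hat J|^2\le Ce^{-cl}R^{-d}$. This proves the first bound. For the second, insert $|e^{ik\cdot z}-1|\le2(|k||z|)^{1/2}$ in the first region. This gains a factor $(|z|/R)^{1/2}l^{-1/(2\alpha)}$, and $1/(2\alpha)>\frac14$. ∎

#### 4.2.2. Expansion to second order

For $l\ge2$, let $P_l$ be the law of the sum of $l$ jumps and $l-2$ piece displacements, all independent. It satisfies the bounds of Lemma 4.1. Put
$$
\beta=\bar Z\sum_{l\ge2}(l-1)q^lP_l(o).
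$$

**Lemma 4.2.** *Assume (H) and (4.5). With constants depending on $K$, we have $\mathbb P(I\ne0)\le C\nu g$, $\beta\asymp g\log\lambda$, and*
$$
\log\frac{V'}V=-\beta+e_1+O(\nu^{10}g^2),\qquad \log\frac{u'}u=-4\beta+e_2+O(\nu^{10}g^2),\tag{4.8}
$$
*where $|e_i|\le Cg$. If (4.5) holds for two ratios $\lambda<\tilde\lambda$ from the same scale $R$, then*
$$
|e_i(\lambda)-e_i(\tilde\lambda)|\le Cg\lambda^{-\alpha/16}.\tag{4.9}
$$

*Proof.* **Step 1: the size of $\beta$.** The upper bound follows from Lemma 4.1. For even $l$, $P_l$ is the convolution square of a symmetric law. That law has mass at least $\frac12$ in a ball of radius $CRl^{1/\alpha}$, by truncation of the jumps and the bound on $\|\varrho\|_2$. The Schwarz inequality gives $P_l(o)\ge cR^{-d}l^{-2}$. Summing over even $l\le\nu$ gives the lower bound.

**Step 2: forests.** Condition on the number and shapes of the pieces. Two given pieces meet exactly when the sum of the jumps between them lies in a set whose size is their value of $Z$. Suppose that $f$ pairs of pieces form a forest. The corresponding linear forms in the jumps are then independent, so their values determine some $f$ jumps once the others are fixed. Since $\|J\|_\infty\le CR^{-d}$, all $f$ pairs meet with conditional probability at most $\prod(CR^{-d}Z)$, the product being over the pairs.

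The same argument applies to two chains whose relative translation $z$ is summed over $\mathbb Z^d$. If the forest contains a pair joining the two chains, then $z$ can be one of the determined variables, and one factor $R^{-d}$ is absent. By Hölder's inequality and (H), a product of at most three factors $Z/\bar Z$ or $\tau/T$ has bounded expectation.

**Step 3: three expansions.** Let $\pi_l$ be the probability that two pieces separated by $l$ jumps meet. Lemma 4.1 gives $\pi_l\le Cg\bar l^{\,-2}$. Put
$$
\Sigma=\mathbb EI=\nu\sum_{l\ge1}q^l\pi_l\le C\nu g.
$$
Any two distinct pairs form a forest. So Bonferroni's inequality and (4.6) give
$$
\chi'=\chi\nu\big(1-\Sigma+O(\nu^{10}g^2)\big).\tag{4.10}
$$

To compute $\chi'T'$, mark one piece of the chain with weight $\tau$, and index it by $0$. Let $\mathbb E^*$ refer to a chain whose piece $0$ is biased by $\tau/T$, with an independent geometric number of pieces on each side. Then
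$$
\chi'T'=\chi T\nu^2\big(1-\mathbb E^*I+O(\nu^{10}g^2)\big).\tag{4.11}
$$

For $\bar Z'$, take two chains at relative translation $z$, and form the graph whose edges are the pairs of pieces that meet. Let $I$ count the edges within either chain and $I^\times$ the edges between the chains. Let $\triangle$ count the triangles containing an edge between the chains; each contains exactly two such edges. Then
$$
(\chi')^2\bar Z'=\chi^2\nu^2\sum_z\mathbb P(I^\times\ge1,\ I=0).
$$
The identity
$$
\mathbf 1_{\{I^\times\ge1,\,I=0\}}=I^\times-\binom{I^\times}2-I^\times I+\triangle
$$
holds if $I^\times=0$, if there are at most two edges, or if the edges form a single triangle. In every other case the graph contains a three-edge forest with an edge between the chains. The discrepancy is then at most a constant times the fourth power of the number of pieces. By Step 2, its expectation summed over $z$ is $O(\nu^{10}\bar Zg^2)$.

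Now mark one edge between the chains, and index both of its pieces by $0$. Let $\mathbb E^{**}$ refer to the following law. The marked pair is biased by $Z/\bar Z$ and placed uniformly among the $Z$ relative positions where it meets. Each marked piece is then extended on both sides by independent geometric numbers of pieces. If $\triangle_0$ counts the triangles through the marked edge, we obtain
$$
(\chi')^2\bar Z'=\chi^2\bar Z\nu^4\Big(1-\mathbb E^{**}\big[I+\tfrac12(I^\times-1)-\tfrac12\triangle_0\big]+O(\nu^{10}g^2)\Big).\tag{4.12}
$$

**Step 4: the first-order terms.** Under $\mathbb E^*$ or $\mathbb E^{**}$, the pairs other than the marked edge are of three kinds.

*(i) Both pieces lie strictly on the same side of a marked piece.* Each side contributes
$$
\sum_{i,l\ge1}q^{i+l}\pi_l=\Sigma-\sum_lq^l\pi_l.
$$
There are two sides in (4.11) and four in (4.12). By (4.10), the terms $\Sigma$ cancel in $V'=\chi'T'/(\chi')^2$ and in $u'=(\chi')^2\bar Z'/(\chi')^4$.

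*(ii) One piece is marked, and the other is $l$ jumps away.* There are $O(1)$ such pairs for each $l$, each present with probability $q^l$. By Lemma 4.1 and Hölder's inequality, each meets with probability at most $Cg\bar l^{\,-2}$. The same bound applies to a triangle through the marked edge whose third piece is $l$ jumps away.

*(iii) Neither piece is marked, and they are linked through the marked pieces by $l$ jumps.* The pair is present with probability $q^l$, and $l-2$ unmarked pieces lie between its members. Condition on the pair's shapes and on the marked pieces. The meeting probability is a sum of $Z$ values of $P_l$, at points whose norms are at most a constant times the sum of the radii of these pieces. The pair is unbiased. So Lemma 4.1, Hölder's inequality and (H) show that it meets with probability
$$
\bar ZP_l(o)+O(g\bar l^{\,-9/4}).
$$

Each chain has $l-1$ pairs of kind (iii), and there are $4(l-1)$ such pairs between the two chains. Their main terms contribute $\beta$ in (4.11) and $2\beta+\frac12\cdot4\beta=4\beta$ in (4.12). This proves (4.8) with
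$$
e_i=\sum_{l\ge1}q^l\varepsilon_{i,l},\qquad |\varepsilon_{i,l}|\le Cg\,l\,\bar l^{\,-9/4}.
$$
In particular, $|e_i|\le Cg$.

**Step 5: dependence on $\lambda$.** Each $\varepsilon_{i,l}$ is a linear combination, with bounded coefficients, of $O(l)$ terms. Each term is one of the above probabilities or $\bar ZP_l(o)$, and depends on $\lambda$ only through the laws of $l$ jumps. If the law of one jump is replaced by counting measure, the term is at most $C\bar Z$.

The jump laws for $\lambda$ and $\tilde\lambda$ differ by at most $CR^{-d}\lambda^{-\alpha}$ in the supremum norm. Changing one jump at a time therefore changes $\varepsilon_{i,l}$ by at most $Cgl^2\lambda^{-\alpha}$. Also, $1-q^l\le Cl\lambda^{-\alpha}$ for both ratios. Splitting the sum at $l_0$ gives
$$
|e_i(\lambda)-e_i(\tilde\lambda)|\le Cg\big(l_0^3\lambda^{-\alpha}+l_0^{-1/4}\big).
$$
Taking $l_0=\lambda^{\alpha/4}$ proves (4.9). ∎

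#### 4.2.3. Advancing the induction

**Lemma 4.3.** *There is a $K$ such that (H) and (4.5) imply (H) at scale $R'$.*

*Proof.* In this proof $C_0$ does not depend on $K$, and $o(1)$ refers to $\lambda\to\infty$ and $\nu^{10}g\to0$. Lemma 4.2 gives $\mathbb P(I=0)=1-o(1)$, $T'\sim\nu T$ and $\bar Z'\sim\nu^2\bar Z$. It thus suffices to estimate unconditioned chains.

If both chains have at most $n$ pieces, then $Z'\le\sum_{i,j<n}Z(\omega_i,\tilde\omega_j)$, where we add independent pieces as needed. Group the terms by $j-i \bmod n$, as in Hoeffding's treatment of $U$-statistics. Each group is a sum of $n$ independent copies of $Z$. By the Marcinkiewicz–Zygmund inequality, its $L^3$ norm is at most $n\bar Z+C_0\sqrt n\|Z\|_3$. Hence
$$
\|Z'\|_3\le C_0(\nu^2+K\nu^{3/2})\bar Z.
$$
Doob's inequality, with $\sum_y|y|^2J(y)\le C_0R^2\lambda^{2-\alpha}$, gives
$$
\|\varrho'\|_2^2\le C_0(K^2\nu+\lambda^2)R^2.
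$$
Since $\alpha<2$, the first two conditions of (H) follow by choosing $K$ large and then $\lambda$ large.

Let $M(s)=\mathbb Ee^{s\tau}$. The corresponding transform for an unconditioned chain is
$$
\frac{M(s)}{1+\nu q(1-M(s))}.\tag{4.13}
$$
At $s=1/(4T')$ it equals $\frac43+o(1)$, which gives the third condition.

For $1/T'\le|\theta|\le\pi$ we have $\nu q|1-M(i\theta)|\ge0.95$. When $|\theta|T$ is below a small constant, this follows by Taylor expansion. Otherwise it follows from (P4), as $\nu$ is large. Since $\operatorname{Re}(1-M(i\theta))\ge0$, the modulus of (4.13) at $s=i\theta$ is at most $(1+0.95^2)^{-1/2}<0.73$. This gives the fourth condition. ∎

#### 4.2.4. Completion of the proof

We write the index $j$ for the scale $R_j$. Fix $K$ as in Lemma 4.3. Choose $\Lambda$ so large that, for $\lambda=\Lambda$, we have $4\beta-|e_2|\ge2g$ in Lemma 4.2 and $w_j/w_{j+1}\ge2$. Put $\delta=\frac12\inf_jw_{j+1}/w_j\asymp\Lambda^{-\alpha}$, which does not depend on $m$. Then take $L$ large.

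Suppose that (H) holds at $R_j$, with $|\eta_j|\le\delta$ and $u_j\le1$. Then $\chi_j\asymp(R_j/L)^\alpha$, so $g_j\asymp L^{-d}u_j$ and (4.5) holds for $\lambda=\Lambda$. Lemmas 4.2 and 4.3 and (4.6) give (H) at $R_{j+1}$, together with
$$
g_j\le\log\frac{u_j}{u_{j+1}}\le C_\Lambda g_j,\qquad \eta_{j+1}=\frac{w_j}{w_{j+1}}\eta_j+O_\Lambda(g_j).\tag{4.14}
$$

We select $m$ by nested intervals, in the manner of Bleher and Sinai [3]. Initially $u_0=1$ and $\eta_0=1/m-1$. Suppose that $\eta_j$ runs through $[-\delta,\delta]$ as $m$ runs through a closed interval on which the above assumptions hold. On that interval $\chi_{j+1}$ is a convergent power series, so $\eta_{j+1}$ is continuous and decreasing. By (4.14), it runs through $[-\delta,\delta]$ on a closed subinterval. Fix an $m$ in the intersection of all these intervals. Constants may now depend on $L$ and $\Lambda$.

The first part of (4.14) gives $u_{j+1}^{-1}-u_j^{-1}\asymp1$, so $g_j\asymp u_j\asymp1/j$. The second part gives $|\eta_j|\le\frac12|\eta_{j+1}|+C/j$. Since $\eta_j$ is bounded, $\eta_j=O(1/j)$. This proves (P1). Hypothesis (H) gives (P3), (P4) and the exponential moment in (P2). It remains to find the asymptotics of $V_j$.

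For large $j$, (4.5) holds at $R_j$ for every ratio $\lambda=\Lambda^k$ with $\lambda^\alpha\asymp j^{1/20}$. For these ratios, $\nu^{10}g_j^2=O(j^{-3/2})$. The term $\beta$ cancels in $V^4/u$, so (4.8) gives
$$
\log\frac{V_{j+k}^4}{u_{j+k}}-\log\frac{V_j^4}{u_j}=4e_1(\Lambda^k)-e_2(\Lambda^k)+O(j^{-3/2}).
$$
Subtract this from the same equation with $k+1$ in place of $k$, and use (4.9). Every large integer $i$ can be written as $j+k$ with such $j$ and $k$. Hence the increments of $\log(V_i^4/u_i)$ are $O(i^{-1-1/320})$. They are summable, so $V_i^4/u_i$ converges to a positive limit.

Finally, we identify the asymptotics of $u_j$. Let $R,l\to\infty$ with $l/\nu\to0$. By (1.1) and (1.2),
$$
l\Big(1-\hat J\big(k/(Rl^{1/\alpha})\big)\Big)\to c_0|k|^\alpha\qquad[k\in\mathbb R^d]
$$
for some $c_0>0$. Indeed, the omitted steps of length at most $R$ contribute $O(l^{1-2/\alpha})$, and those longer than $R'$ contribute $O(l/\nu)$. The $l-2$ piece displacements in $P_l$ also contribute only $O(l^{1-2/\alpha})$. Fourier inversion, with the bounds from the proof of Lemma 4.1, gives
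$$
R^dl^2P_l(o)\to c_1=(2\pi)^{-d}\int_{\mathbb R^d}e^{-c_0|k|^\alpha}\,dk.
$$
Therefore $\beta\sim c_1\alpha\,g\log\lambda$ as $R,\lambda\to\infty$.

By (P1) and (1.2), $g_j/u_j=\chi_j^2/R_j^d$ converges to a positive limit. For the ratios $\lambda=\Lambda^k$ used above, (4.8) now gives $u_{j+k}^{-1}-u_j^{-1}\sim c_2k$ with $c_2>0$. Summing over consecutive such ranges, and using that $u_j$ is decreasing, we get $u_j\sim1/(c_2j)$. Consequently $V_j\sim V(\log R_j)^{-1/4}$ for some $V\in(0,\infty)$. This proves (P2) and completes the proof of Proposition 3.2. ∎
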